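\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{condition}[thm]{Condition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\o}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\pics}{\operatorname{\mathbf{Pic}}}
\newcommand{\picl}{\operatorname{Pic}^{\rm loc}}
\newcommand{\picls}{\operatorname{\mathbf{Pic}}^{\rm loc}}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\cls}{\operatorname{\mathbf{Cl}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\hot}{\mathbin{\hat\otimes}}

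\begin{document}

\title{Class group schemes over complete local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $(A,\m)$ be a complete, normal, local domain with algebraically closed residue field $k$. Its {\it divisor class group} $\cl(A)$ contains the {\it local Picard group} $\picl(A):=\pic(\spec A\setminus\{\m\})$. The two agree for isolated singularities, but in general $\cl(A)$ is much larger. Divisor classes move in continuous families, which leads to two problems.

\begin{ques}[Algebraic structure]\label{q1}
Is $\cl(A)$ the group of $k$-points of a natural group scheme?
\end{ques}

\begin{ques}[Theorem of the base]\label{q2}
If so, is the group of its components finitely generated? Which classes become torsion in it?
\end{ques}

Mumford \cite{Mum} treated complex surfaces. Grothendieck \cite[XIII.5]{SGA2} then asked for an algebraic, or at least pro-algebraic, structure on $\picl(A)$, in mixed characteristic as well. Two methods have been available.

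The first goes through a resolution of $\spec A$ and the Picard schemes of the thickenings of its closed fiber. It is due to Grothendieck and Lipman \cite{Lip74, Lip76}; see also \cite{Dan, Sto}. When $k$ has positive characteristic and $\dim A\geq 4$, it is conditional on resolution of singularities.

The second, due to Boutot \cite{Bou}, constructs a group scheme for $\picl(A)$ when $A$ contains a field and $\dim A\geq3$. Koll\'ar \cite{Kol} proved Lefschetz-type theorems for this scheme, for rings essentially of finite type over a field. He conjectured them for all excellent rings, where the scheme itself had not been constructed. Boutot's method does not reach Weil divisors on non-isolated singularities, since these are not determined by finite jets and can depend on infinitely many parameters. For instance, if $B$ is the completed cone over a plane cubic $C$, then $\cl(B[[t]])$ contains $\pic^{\circ}_C(k[[t]])$.

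We answer both questions without using resolution. The natural setting is somewhat more general.

\begin{condition}\label{cond}
$(A,\m)$ is a complete Noetherian local ring, of equal or mixed characteristic, whose residue field $k$ is algebraically closed of characteristic $p>0$. $Y$ is a normal, integral, projective $A$-scheme and $V\subset Y$ is a {\it big} open set, that is, $Y\setminus V$ has codimension $\geq 2$.
\end{condition}

For a perfect $k$-algebra $R$ with Witt vectors $W(R)$, set
$$
A_R:=\varprojlim_n\ (A/\m^n)\otimes_{W(k)}W(R)\quad\mbox{and}\quad V_R:=V\times_{\spec A}\spec A_R.
$$
We use the $v$-topology on perfect schemes \cite{BS}.

\begin{thm}\label{main}
Assume Condition \ref{cond}. The $v$-sheaf associated to $R\mapsto \pic(V_R)$ is represented by a perfect commutative group scheme $\pics_V$ over $k$, with the following properties.
\begin{enumerate}
\item $\pics_V(K)=\pic(V_K)$ for every algebraically closed field $K\supset k$.
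\item The identity component $\pics^{\circ}_V$ is open. It is an extension of the perfection of a semiabelian variety by a pro-unipotent group.
\item $\pics_V/\pics_V^{\circ}$ is a finitely generated abelian group.
\item Restriction to a smaller big open set is a closed immersion.
\end{enumerate}
\end{thm}

\begin{say}[Special cases]\label{special}
If $V$ is the regular locus of $Y$, we get the {\it class group scheme} $\cls_Y$, with $\cls_Y(k)=\cl(Y)$. For $Y=\spec A$ we write $\cls_A$. The preimage of the torsion of its component group is denoted by $\cls^{\tau}_A$.

If $V$ is the punctured spectrum of a normal $A$, we get a closed subgroup $\picls_A\subset\cls_A$. Its identity component is the perfection of an algebraic group; see (\ref{picloc.pf}). The case $V=Y$ is the one studied by Lipman.
\end{say}

Here are two consequences. The first is a local analog of the finite generation of class groups of arithmetic schemes.

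\begin{cor}\label{finite.cor}
Let $A_0$ be a complete, normal, local domain with finite residue field of characteristic $p$. Then $\cl(A_0)\cong{\mathbb Z}^r\oplus\Gamma$, where $\Gamma$ is profinite and has an open pro-$p$ subgroup.
\end{cor}

The second is a Lang--N\'eron theorem for fields like $k((x_1,\dots,x_n))$. For $n=1$ it follows from the existence of N\'eron models.

\begin{cor}\label{LN.cor}
Let $A$ be a domain as in Condition \ref{cond}, $F$ its fraction field and ${\mathcal B}$ an abelian variety over $F$. Let $Y$ be a normal projective model of the dual of ${\mathcal B}$. Then $\cls_Y^{\circ}(k)$ maps to ${\mathcal B}(F)$ with finitely generated cokernel.
\end{cor}

Koll\'ar \cite{Kol} also asks how to recognize the classes that are torsion modulo the identity component. If $L\in\cl(A)$ is represented by a reflexive module $M$, let $\ft(L)\subset A$ be the {\it trace ideal}, the image of $M\otimes\operatorname{Hom}(M,A)\to A$. Set
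$$
\nu(L):=\max\{r:\ft(L)\subset\m^r\}.
$$

\begin{thm}\label{num}
Let $A$ be as in Condition \ref{cond} and normal. For $L\in\cl(A)$ the following are equivalent.
\begin{enumerate}
\item $L\in\cls_A^{\tau}$.
\item $\nu(L^n)$ is bounded.
\item $\nu(L^n)=o(n)$ as $n\to\infty$.
\end{enumerate}
\end{thm}

Condition (3) is a form of the notion of a numerically Cartier divisor in \cite{BFF}. It leads to a Lefschetz theorem for Weil divisors.

\begin{thm}\label{lef}
Let $A$ be as in Condition \ref{cond}, normal and of dimension $\geq 4$. For $0\neq f\in\m$ let $D^{\circ}$ be the punctured spectrum of $A/f$, and let $V\subset\spec A$ be any open set containing $D^{\circ}$. Then the line bundles that are trivial on $D^{\circ}$ form a closed, pro-unipotent subgroup of $\pics_V$.

In particular, the kernel of the restriction of $\picls_A$ to $D^{\circ}$ is the perfection of a unipotent algebraic group.
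\end{thm}

The last assertion is, after perfection, Koll\'ar's conjecture for normal rings of positive residue characteristic. For normal rings containing ${\mathbb F}_p$, Bhatt and de Jong \cite{BdJ} showed that this kernel is $p$-power torsion. It is trivial if $A$ has depth $\geq3$ \cite{Stacks}. Unlike these results, Theorem \ref{lef} does not require the divisor class to be Cartier away from $D^{\circ}$.

\begin{rem}
Theorem \ref{main} fails if divisors are removed. Deleting two general points from an elliptic curve divides its Picard variety by a dense cyclic subgroup. It also fails for non-normal surfaces, and Theorem \ref{lef} fails for the 3-fold node; see the examples in \cite{Kol}. We do not treat Koll\'ar's conjectures for non-normal rings, nor residue characteristic $0$, where resolutions exist.
\end{rem}

\section{Outline of the proofs}

The essential case is $\cl(A)$. The construction has four ingredients.
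\begin{itemize}
\item On a punctured spectrum, a line bundle is determined by a finite jet, and triviality is a closed condition. This is proved in Section \ref{fam.sec} by the methods of Elkik and Ramanujam.
\item The classes with bounded $\nu(L^n)$ form a subgroup $\cl^{\tau}(A)$ with finitely generated quotient, and their trace ideals are uniformly large. We deduce this from Gabber's local uniformization in Section \ref{bound.sec}.
\item Countably many irreducible families contain all divisor classes; see Section \ref{count.sec}.
\item A divisor class is determined by its restrictions to the thickenings $S_n$ of one surface section; see Section \ref{surf.sec}.
\end{itemize}

A general surface section meets the singular locus only at $\m$, so Weil divisors restrict to line bundles on the punctured spectra of the $S_n$. The local Picard groups of these non-reduced surfaces are infinite dimensional. However, boundedness forces the image of $\cl^{\tau}(A)$ in each of them to be an algebraic group $G_n$. In Section \ref{constr.sec} we show that $\cls^{\tau}_A=\varprojlim G_n$. Its component group is profinite by construction and countable by the third ingredient, hence finite.

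All the other schemes $\pics_V$ are closed subgroups of the class group scheme of a cone; see Section \ref{other.sec}.

\section{Families on punctured spectra}\label{fam.sec}

\begin{say}[Conventions]
In this section $(B,\m)$ is a complete Noetherian local ring with algebraically closed residue field $k$, viewed as an algebra over $W:=W(k)$. Everything extends to finite products of such rings. For use in Lemma \ref{cartier} we allow $\operatorname{char}k=0$ here. In that case we fix a coefficient field, set $W(R):=R$ and ignore the word ``perfect.''

For a flat $W$-algebra $P$ and a finite $B$-module $M$ set $M\hot P:=\varprojlim (M/\m^nM)\otimes_WP$. This is exact in $M$ by the Artin--Rees lemma. Hence $B\hot P$ is flat over $B$ and $M\hot P=M\otimes_B(B\hot P)$. Write $M_R:=M\hot W(R)$. If $K$ is a perfect field, then $B\to B_K$ is formally smooth, hence regular by Andr\'e's theorem.

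From now on a {\it variety} is the perfection of a separated $k$-scheme of finite type, and {\it algebraic group} is understood in the same way. In Witt coordinates, $R\mapsto(M/\m^nM)_R$ is an affine space. Thus the solutions in $B_R$ of a system of polynomial equations in countably many unknowns are the $R$-points of a countably generated, perfect, affine $k$-scheme.
\end{say}

\begin{say}[Line bundles as matrices]\label{matrix}
Let $V\subset\spec B$ be open, and assume that $B$ has depth $\geq2$ along its complement. Then $H^0(V_R,\o)=B_R$ by flatness. Given a line bundle $L$ on $V_R$, choose generating sections $s_1,\dots,s_b$ of $L$ and $t_1,\dots,t_b$ of $L^{-1}$. The matrix $E=(s_it_j)$ has entries in $B_R$. It has {\it rank one}, by which we mean that its $2\times2$ minors vanish.

Conversely, let $E$ have rank one and let $I(E)$ be the ideal of its entries. The rows of $E$ span a line bundle $L_E$ outside the zero set of $I(E)$. Tensor products and duals correspond to Kronecker products and transposes. The bundle $L$ is trivial iff $E=uv^T$ for some $u,v\in B_R^b$. The same applies over $B\hot P$.

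The ideal $\ft(L)$ is generated by all the products $st$ of sections of $L$ and $L^{-1}$. Suppose that $R$ is a field and $\m^N\subset\ft(L)+J$ for an ideal $J$. By Nakayama's lemma we can then achieve $\m^N\subset I(E)+J$ using only $b=\len(B/\m^{N+1})$ pairs of sections.
\end{say}

The next lemma is a special case of Elkik's approximation theorem \cite{Elk}. We give the proof since our rings are not Noetherian.

\begin{lem}\label{elkik}
Given $m>N\geq1$, there is an $n$ such that the following hold for every $P$ and every square matrix $E$ over $B\hot P$ with $\m^N\subset I(E)$.
\begin{enumerate}
\item If $E$ has rank one modulo $\m^n$, then it is congruent modulo $\m^m$ to a rank one matrix.
\item If $E$ and $E'$ have rank one and $E'\equiv E\bmod\m^n$, then $E'=g_1Eg_2$ for matrices $g_i\equiv1\bmod\m^m$.
\end{enumerate}
\end{lem}

Proof. We use induction on $\dim B$, the case $\dim B=0$ being clear. Pick $t\in\m^N$ with $\dim B/t<\dim B$. Pick $h\geq m+3$ such that $t^{h-3}B$ has no $t$-power torsion. By flatness, neither has $t^{h-3}(B\hot P)$.

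Apply the inductive hypothesis to $B/t^h$. We may then assume in (1) that $E$ has rank one modulo $t^h$, and in (2) that $E'\equiv E\bmod t^h$. We still have $t\in I(E)$, so $t=\tr(E\Theta)$ for some matrix $\Theta$. All corrections below are divisible by $t^{h-3}$, so it is enough to work in the quotient $C$ of $B\hot P$ by its $t$-power torsion. This ring is $t$-adically complete.

(1) We have $E\Theta E\equiv tE\bmod t^h$. Thus for $e:=E\Theta/t$ the matrix $z:=e^2-e$ has entries in $t^{h-2}C$. The series $\theta(z)=\frac12\bigl((1+4z)^{-1/2}-1\bigr)$ lies in $z{\mathbb Z}[[z]]$, and $e':=e+(2e-1)\theta(z)$ is an idempotent with $e'-e$ divisible by $t^{h-3}$. The idempotent $\wedge^2e'$ has entries in $t^{h-4}C$, so it is zero. Therefore $e'E$ has rank one, and $e'E\equiv E\bmod t^{h-3}$.

(2) Set $g_1=1+(E'-E)\Theta/t$ and $g_2=1+\Theta(E'-E)/t$. Since $E\Theta E=tE$,
$$
g_1Eg_2=t^{-2}E'\Theta E\Theta E'=\lambda E',\quad\mbox{where}\quad
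\lambda=t^{-2}\tr(E'\Theta E\Theta)\equiv1\bmod t^{h-2}.
$$
Now replace $g_1$ by $\lambda^{-1}g_1$. \qed

\medskip
For the rest of the section, $B$ has depth $\geq2$ and $U$ is its punctured spectrum.

\begin{cor}\label{lfp}
{\rm(1)} The functor $P\mapsto\pic\bigl(U\times_B\spec(B\hot P)\bigr)$ commutes with filtered colimits. Hence so does $R\mapsto\pic(U_R)$.

{\rm(2)} For every $N$ there is an affine variety $T=\spec R$ and a line bundle on $U_R$ whose geometric fibers include all line bundles $L$ with $\m^N\subset\ft(L)$, over all algebraically closed fields.
\end{cor}

Proof. (1) Modulo $\m^n$, a matrix $E$ and the conditions on it are defined at a finite stage. Apply (\ref{elkik}.1) there, and then (\ref{elkik}.2). This gives surjectivity. For injectivity, approximate $u$ and $v$ in $E=uv^T$ and apply (\ref{elkik}.2).

(2) Let $T$ parametrize rank one matrices modulo $\m^n$ of the size given in (\ref{matrix}), together with coefficients expressing the generators of $\m^N$ in terms of their entries. Lift the tautological matrix by (\ref{elkik}.1) and use (\ref{elkik}.2). \qed

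\begin{prop}\label{closed}
Let $L$ be a line bundle on $U_R$. The set $Z\subset\spec R$ over which the geometric fibers of $L$ are trivial is closed, and $L$ becomes trivial on a $v$-cover of $Z$.
\end{prop}

Proof. By (\ref{lfp}.1) we may assume that $\spec R$ is a variety. By (\ref{elkik}.2), for a suitable $n$, a fiber is trivial iff $E\equiv uv^T\bmod \m^n$ is solvable there. Thus $Z$ is constructible. Cover the components of its closure by smooth alterations \cite{dJ}. It remains to show that if $R$ is the perfection of a smooth domain and the geometric generic fiber is trivial, then $L$ is trivial locally on $\spec R$.

We may assume that this domain lifts to an \'etale $W[s_1,\dots,s_r]$-algebra $P$. Then $W(R)$ is the $p$-adic completion of $\bigcup_jP[s_1^{1/p^j},\dots,s_r^{1/p^j}]$. By (\ref{lfp}.1), after replacing $P$ by one of these rings, $L$ is defined over the Noetherian ring $C=B\hot P$. (In characteristic $0$ take $P=R$.) The module $M$ of sections of $L$ is finite and commutes with flat base change. By faithful flatness it is free at the prime $\m C$. We need to prove that it is free at all closed points, so we may assume that $C=B[[s_1,\dots,s_r]]$ with $r\geq1$.

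Now we follow Ramanujam's argument \cite[21.14]{EGA}. Choose $\sigma\in M$ generating $M$ at $\m C$. Let $\Delta\subset U\times_B\spec C$ be its zero scheme and $I\subset C$ the ideal of its closure. Then $I\not\subset\m C$. After a linear change of variables, Weierstrass preparation shows that $C/I$ is finite over $B':=B[[s_1,\dots,s_{r-1}]]$ and is generated by the powers of $s:=s_r$.

The fibers of $\spec C\to\spec B'$ are integral, and $\Delta$ contains none of their generic points. So $\Delta$ is a relative Cartier divisor, finite and flat over $U':=U\times_B\spec B'$. The characteristic polynomial $\chi$ of $s$ acting on $\o_\Delta$ has coefficients in $H^0(U',\o)=B'$. There are surjections
$$
B'[s]/(\chi)\to C/(\chi)\to C/I.
$$
Over $U'$ their composite is a surjection of vector bundles of the same rank. Hence $\Delta$ is defined by the single equation $\chi(s)=0$, and $L$ is trivial. \qed

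\section{Boundedness}\label{bound.sec}

In this section $A$ is normal of dimension $d\geq2$ and $X=\spec A$. We fix a big open set $V$ in the regular locus, with $\m\in Z:=X\setminus V$. Thus $\cl(A)=\pic(V)$. Set
$$
\cl^{\tau}(A):=\{L\in\cl(A):\nu(L^n)\mbox{ is bounded for }n\geq1\}.
$$
Trace ideals commute with flat base change, so this condition does not change under $A\to A_K$.

We use the theorem of Izumi and Rees \cite{Rees, HS}: if $w$ is a divisorial valuation centered at the maximal ideal $\m$ of a complete local domain, then $w\leq C\ord_{\m}$ on that domain, for some constant $C$.

\begin{thm}\label{bound}
Assume that $k$ is uncountable.
\begin{enumerate}
\item $\cl^{\tau}(A)$ is a subgroup, and $\cl(A)/\cl^{\tau}(A)$ is free of finite rank.
\item There is an ideal ${\mathfrak c}\subset A$ of height $\geq2$ that lies in the integral closure of $\ft(L)$ for every $L\in\cl^{\tau}(A)$.
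\item For any norm on $\bigl(\cl(A)/\cl^{\tau}(A)\bigr)\otimes{\mathbb R}$ there is a constant $C$ such that $\|L\|\leq C\nu(L)$ for every $L\in \cl(A)$.
\end{enumerate}
\end{thm}

Proof. {\it Step 1} (An alteration). Gabber's weak local uniformization theorem \cite[VII.1.1]{ILO}, together with \cite[II.3.2.1]{ILO}, gives
\begin{enumerate}
\item[(i)] an alteration $\pi:\tilde X\to X$ with a finite open cover $\tilde X=\bigcup U_i$, and
\item[(ii)] dominant $X$-morphisms $U_i\to X_i$ to regular integral schemes $X_i$.
\end{enumerate}
These properties persist under further alterations. So we may assume that $\tilde X$ is normal and projective, and that the preimages of $\m$ and $Z$ support effective Cartier divisors $F$ and $\Xi$.

Let ${\mathcal D}$ be the sheaf of Cartier divisors supported on $\Xi$. Its groups of sections are finitely generated and free. We measure their elements by the size of the coefficients along the components of $\Xi$.

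Let $L\in\pic(V)$. Its pull-back extends to $X_i$, hence to $U_i$. On the overlaps these extensions differ by sections of ${\mathcal D}$. This defines a homomorphism
$$
c:\cl(A)\to\check H^1(\{U_i\},{\mathcal D}),
$$
and $c(L)=0$ iff $\pi^*L$ extends to a line bundle $\tilde L$ on $\tilde X$. Let ${\mathcal N}\subset\ker c$ consist of those $L$ for which $\tilde L$ can be chosen numerically trivial on $F$. Then $\ker c/{\mathcal N}$ embeds in $\operatorname{Num}(F)/{\mathcal D}(\tilde X)$. Therefore $\cl(A)/{\mathcal N}$ is finitely generated. Let ${\mathcal N}'$ be the preimage of its torsion subgroup.

We prove (2) and (3) with ${\mathcal N}'$ in place of $\cl^{\tau}(A)$. Then (2) shows that $\nu$ is bounded on ${\mathcal N}'$, and (3) shows that $\nu(L^n)$ is unbounded for $L\notin{\mathcal N}'$. So ${\mathcal N}'=\cl^{\tau}(A)$, and the theorem follows.

\medskip
{\it Step 2} (Proof of (2)). Trace ideals have height $\geq2$ and $\ft(L\otimes L')\supset\ft(L)\ft(L')$. So it is enough to treat the finite index subgroup ${\mathcal N}$.

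Set $B:=H^0(\tilde X,\o)$. The map $\tilde X\to\spec B$ is an isomorphism in codimension $1$. By Fujita vanishing over a Noetherian ring \cite[Thms.~1.3 and 1.5]{Kee}, there is an ample $H$ such that $\tilde L\otimes H$ is globally generated for every numerically trivial $\tilde L$. The base ideal of $H^{-1}$ contains ${\mathfrak b}\o_{\tilde X}$ for some ideal ${\mathfrak b}\subset A$ of height $\geq2$. Multiplying sections of $\tilde L^{\pm1}\otimes H$ by sections of $H^{-1}$, we get
$$
\ft(L_B)\,\o_{\tilde X}\supset{\mathfrak b}^2\o_{\tilde X}\quad\mbox{for every }L\in{\mathcal N}.
$$

Let ${\mathfrak f}\subset A$ consist of those $a$ such that multiplication by $a$ on $B$ factors through a finite free $A$-module. It has height $\geq2$. If $a\in{\mathfrak f}$ and $s$ is a section of $L_B$, then $as$ is a $B$-linear combination of sections of $L$. Hence ${\mathfrak f}^2\ft(L_B)\subset\ft(L)B$, and we can take ${\mathfrak c}={\mathfrak f}^2{\mathfrak b}^2$.

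\medskip
{\it Step 3} (Bounding $c(L)$). It suffices to prove (3) on every countable subgroup. For each $L$ in it, choose sections $s$ of $L$ and $t$ of $L^{-1}$ such that $g:=st$ has order $\nu:=\nu(L)$. The implied constants below do not depend on $L$.

All coefficients of $\operatorname{div}(g)$ on $\tilde X$ are $O(\nu)$. For the components of $F$ this is the Izumi--Rees theorem. For the other prime divisors $E$ it then follows from $(\operatorname{div}(g)\cdot F\cdot H^{d-2})=0$ and $(E\cdot F\cdot H^{d-2})\geq1$.

On $X_i$, extend $L$ by taking the closure of the zero divisor of $s$. Let $L_i$ be the pull-back of this extension to $U_i$. Then $s$ and $t$ are regular sections of $L_i$ and $L_i^{-1}$, since this already holds on $X_i$. Their product is $g$, so their orders along the components of $\Xi$ are $O(\nu)$. Thus the cocycle defined by the $L_i$ has size $O(\nu)$.

Fix classes $M_j$ whose images form a basis of $c(\cl(A))$ modulo torsion, and an integer $e>0$ killing this torsion. We may assume that the $M_j$ lie in our subgroup. We have shown that
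$$
L':=\bigl(L\otimes\textstyle\bigotimes_jM_j^{m_j}\bigr)^e\in\ker c\quad\mbox{for some }m_j=O(\nu).
$$
As $\ord_\m$ is comparable to a valuation, $\nu(L')=O(\nu)$. So it remains to prove (3) when $c(L)=0$.

\medskip
{\it Step 4} (Bounding degrees). Now the cocycle of the $L_i$ is a coboundary. The coboundary map is a linear map of lattices, so it is the coboundary of a cochain of size $O(\nu)$. This gives an extension $\tilde L$ for which $s$ and $t$ have orders $O(\nu)$, of either sign, along the components of $\Xi$. For some $a=O(\nu)$, they are regular sections of $\tilde L^{\pm1}(a\Xi)$.

By the Hodge index theorem \cite{Kle}, complete intersection curves on the components of $F$ span the dual of $\operatorname{Num}(F)_{\mathbb R}$. Fix finitely many very general ones that span it, and let $C$ be one of them. The generic point of $C$ is a regular point of $\tilde X$ and lies on just one component of $\Xi$. We may also assume that it lies on no other component of the divisors of our countably many sections.

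Choose an integral surface in $\tilde X$ that contains $C$ and is not contained in $\Xi$. Take a resolution of it \cite{Lip78} and a curve $C'$ on the resolution dominating $C$. The pull-back of $s$ is a nonzero section of $\tilde L(a\Xi)$ that vanishes along $C'$ to some order $\mu=O(\nu)$. Hence
$$
\bigl(\tilde L(a\Xi)\cdot C'\bigr)\geq\mu\,(C'\cdot C').
$$
The same applies to $t$. Together they give $(\tilde L\cdot C)=O(\nu)$, proving (3). \qed

\section{Countability of families}\label{count.sec}

\begin{prop}\label{count}
Let $A$ be as in Condition \ref{cond} and $V$ any $A$-scheme of finite type. There are countably many pairs $(R_i,L_i)$, where $R_i$ is a countably generated perfect domain with a $k$-point and $L_i\in\pic(V_{R_i})$, with the following property. For every algebraically closed $K\supset k$, every line bundle on $V_K$ is a fiber of some $L_i$.
\end{prop}

Proof. We first find a countable subring $A_0\subset A$, over which $V$ is defined, such that the following hold.
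\begin{enumerate}
\item[(a)] A linear equation over $A_0$ that is solvable in $A$ is solvable in $A_0$. If it is homogeneous, its solutions in $A$ are generated by those in $A_0$.
\item[(b)] If $B_0$ is a finite $A_0$-algebra and a domain, then $B:=B_0\otimes_{A_0}A$ is a domain.
\item[(c)] In this case $B[1/b]$ is regular for some $0\neq b\in B_0$.
\end{enumerate}
Each instance of these is achieved by adjoining finitely many elements of $A$. These are the required solutions in (a), the coordinates of a pair of zero divisors in (b), and the coordinates of $b$ in (c). Such a $b$ exists in $B$ since $A$ is excellent. A countable ring has only countably many instances, so an increasing union gives $A_0$.

By (a), $A_0\to A$ is faithfully flat, so $A_0$ is Noetherian. By (b) and (c) its fibers are geometrically regular. Thus $A_0\to A_K$ is regular. By Popescu's theorem \cite{Pop}, $A_K$ is a filtered colimit of smooth $A_0$-algebras $C$. Every line bundle on $V_K$ is therefore defined over some $C$. There are only countably many choices for $C$ and a line bundle over it.

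The functor $R\mapsto\operatorname{Hom}_{A_0}(C,A_R)$ is the limit of a tower of affine space bundles over the perfection of the smooth $k$-scheme $\spec(C\otimes_{A_0}k)$. Its finitely many connected components are integral and have $k$-points. These are the $\spec R_i$. \qed

\section{Surface sections}\label{surf.sec}

Let $A$ be a complete, normal, local domain of dimension $d\geq2$, and $V\subset\spec A$ a big open set. Choose part of a system of parameters $y_1,\dots,y_{d-2}$ whose zero set lies in $V\cup\{\m\}$. Set
$$
J_n:=(y_1^n,\dots,y_{d-2}^n),\quad S_n^{\circ}:=\spec(A/J_n)\setminus\{\m\},\quad A_n:=H^0(S_n^{\circ},\o).
$$
If $V$ is regular, then $S_n^{\circ}$ is Cohen--Macaulay. In this case $A_n$ is a finite, 2-dimensional, Cohen--Macaulay $A$-algebra with punctured spectrum $S_n^{\circ}$.

The following is a formal Lefschetz theorem in the spirit of \cite{SGA2}. With the subscript $R$ omitted, it holds for any residue field.

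\begin{lem}\label{formal}
The map $\{A/J_n\}\to\{A_n\}$ is a pro-isomorphism. Hence $A_R=\varprojlim(A_n)_R$, and a line bundle on $V_R$ is trivial if it is trivial on every $S^{\circ}_{n,R}$.
\end{lem}

Proof. We need to show that $\{H^i_\m(A/J_n)\}$ is pro-zero for $i\leq1$. By local duality this means that $H^{-i}_{J_1}(\omega^{\bullet})=0$, where $\omega^{\bullet}$ is the normalized dualizing complex. Set $K^j:=H^{-j}(\omega^{\bullet})$. It is enough to check that $H^a_{J_1}(K^j)=0$ for $a\geq j-1$. For $j=d$ this holds since $J_1$ has $d-2$ generators. For $j<d$ it holds since $A$ is $S_2$, which gives $\dim K^j\leq j-2$.

It follows that the groups $(A_n)_R^*$ form a system that is pro-isomorphic to a surjective one. So the trivializations can be chosen compatibly. In the limit they factor a matrix of the line bundle as $uv^T$ over $A_R$. \qed

\begin{say}\label{ptors}
Assume that $p\in\m$. Then $H^1$ of a coherent sheaf on $S_n^{\circ}$ is $\m$-power torsion, hence $p$-power torsion. Filtering by square-zero ideals, we see that the kernel of $\pic(S_n^{\circ})\to\pic(S_1^{\circ})$ is $p$-power torsion.
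\end{say}

\section{Construction of the class group scheme}\label{constr.sec}

Let $A$ and $V$ be as in Section \ref{bound.sec}, without the assumption that $k$ is uncountable. We prove (\ref{main}.1--3) for this $V$.

\begin{say}[A universal domain]\label{sat}
Fix an algebraically closed field $\Omega$ of uncountable transcendence degree over $k$. Every divisor class is defined over a countably generated extension of $k$. So nothing below changes when $\Omega$ is enlarged. We use two standard facts.

(1) A countable system of polynomial equations over a countably generated extension of $k$ in $\Omega$ is solvable in $\Omega$ if every finite subsystem is. In particular, the image in a variety of the $\Omega$-points of a countably generated affine scheme is {\it pro-constructible}, meaning a countable intersection of constructible sets.

(2) Let $T$ be a variety, $\sim$ a constructible equivalence relation on it and $T'\subset T(\Omega)$ a pro-constructible union of classes. Assume that $T'/{\sim}$ is a group whose law is induced by a constructible subset of $T^3$, and that all of these are defined over $k$. Then $T'$ is constructible. Moreover, there is an algebraic group $G$ over $k$ and a map $T'\to G$ with constructible graph that induces $T'/{\sim}\cong G(\Omega)$.

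Fact (2) combines three results: constructible quotients exist, type-definable groups in $\omega$-stable theories are definable, and Weil's group chunk theorem in the form due to van den Dries and Hrushovski. See \cite[\S\S3.2, 7.4, 7.5]{Mar}.
\end{say}

\begin{say}[A parameter space]\label{param}
Apply Theorem \ref{bound} to $A_\Omega$. By prime avoidance we can choose $y_1,\dots,y_{d-2}\in A$ as in Section \ref{surf.sec} such that ${\mathfrak c}+J_1A_\Omega$ contains a power of $\m$.

Let $L\in\cl^{\tau}(A_\Omega)$. The ideal generated by $\ft(L)$ in $(A_1)_\Omega$ has multiplicity at most that of ${\mathfrak c}$. This ring is Cohen--Macaulay, so the same number bounds its colength. The kernel and cokernel of $A/J_1\to A_1$ have finite length. Hence there is an $N$ such that
$$
\m^N\subset\ft(L)+J_1A_\Omega\quad\mbox{for every }L\in\cl^{\tau}(A_\Omega).
\eqno{(\ref{param}.1)}
$$

Let ${\mathcal E}$ parametrize sequences $E_1,E_2,\dots$ of rank one matrices, of the size given in (\ref{matrix}), such that
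$$
\m^N\subset I(E_j)+J_1\quad\mbox{and}\quad E_j^T\otimes E_1^{\otimes j}=u_jv_j^T.
$$
We include the $u_j,v_j$ and the coefficients for the inclusions among the unknowns. Thus ${\mathcal E}$ is a countably generated affine scheme. Over a field, $I(E_j)$ has height $\geq2$, so $E_j$ defines a divisor class, which is the $j$th power of the class of $E_1$. These classes have $\nu\leq N$. Together with (\ref{param}.1), this shows that the class of $E_1$ gives a surjection ${\mathcal E}(\Omega)\to\cl^{\tau}(A_\Omega)$.
\end{say}

\begin{say}[The construction]\label{constr}
{\it Step 1} (The groups $G_n$). Fix $n$. By (\ref{param}.1) and (\ref{lfp}.2) applied to $A_n$, one variety $T$ parametrizes all restrictions of $\cl^{\tau}(A_\Omega)$ to $S_n^{\circ}$. Let $T'\subset T(\Omega)$ be the set of points giving such restrictions.

By Proposition \ref{closed}, isomorphism is a closed relation on $T$, and the graph of the tensor product is closed in $T^3$. For the same reason $T'$ is the image of a closed subset of $T\times{\mathcal E}$. Thus (\ref{sat}) gives an algebraic group $G_n$ whose $\Omega$-points are exactly these restrictions.

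The generic point of $G_n^{\circ}$ lifts to $T'$ after a finite field extension, which is separable since our fields are perfect. Spreading out and translating by $k$-points, we see that $G_n$ has an \'etale cover carrying a tautological family of line bundles.

\medskip
{\it Step 2} (Families give morphisms). Let $L$ be a line bundle on $S^{\circ}_{n,R}$. We claim that the locus where its fibers lie in $G_n$ is closed in $\spec R$, and that on it the classifying map to $G_n$ is a morphism.

By (\ref{lfp}.1) we may assume that $Q:=\spec R$ is a variety. The locus is then constructible. So we may assume that $Q$ is irreducible and that the generic fiber lies in $G_n$. The classifying map is a morphism on a dense open set. As in Weil's extension theorem, consider
$$
\{(q,q',g):L_q\otimes L_{q'}^{-1}\cong g\}\subset Q\times Q\times G_n.
$$
This is closed by Step 1 and Proposition \ref{closed}. Its fiber over $q'$ injects into $Q$. The fiber has dimension $\dim Q$ at $(q',q',0)$ for general $q'$, hence for every $q'$ by semicontinuity. So $L_q\otimes L_{q'}^{-1}\in G_n$ for general $q$, which gives $L_{q'}\in G_n$.

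Each such fiber is thus a translate of the graph $\Delta\subset Q\times G_n$ of the classifying map. So $\Delta$ is closed and has dimension $\dim Q$ at every point. If $Q$ is normal, then the bijection $\Delta\to Q$ is an isomorphism by Zariski's main theorem. In general the normalization of $Q$ surjects onto $\Delta$. Hence $\Delta\to Q$ is a universal homeomorphism of perfect schemes, so it is an isomorphism.

\medskip
{\it Step 3} (The limit). By Steps 1 and 2, restriction gives surjective morphisms $G_{n+1}\to G_n$. Their kernels are unipotent by (\ref{ptors}). Thus $G:=\varprojlim G_n$ is a quasi-compact group scheme, and $G\to G_1$ has pro-unipotent kernel.

The map $\cl^{\tau}(A_\Omega)\to G(\Omega)$ is injective by Lemma \ref{formal}. It is surjective by (\ref{sat}.1) applied to ${\mathcal E}$. By Lemma \ref{formal} again, a class lies in $\cl^{\tau}$ as soon as all its restrictions lie in the $G_n$. Hence, for any line bundle on $V_R$, the locus where the fibers lie in $\cl^{\tau}$ is closed, and it comes with a morphism to $G$.

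\medskip
{\it Step 4} (Smaller fields). Let $K\subset\Omega$ be algebraically closed, and let $L\in\cl^{\tau}(A_\Omega)$ give a $K$-point of $G$. We show that $L$ is defined over $K$.

The restrictions of $L$ descend to line bundles $L_n$ on $S^{\circ}_{n,K}$. Choose isomorphisms $L_{n+1}|_{S_n^{\circ}}\cong L_n$. For $m\geq n$, the image of $H^0(L_m)\to H^0(L_n)$ generates $L_n$, and its colength is bounded independently of $m$. Indeed, this can be checked over $\Omega$, where the image contains the restrictions of the sections of $L$. So these images stabilize, and the $L_n$ have compatible systems of generating sections $s_i$. Likewise we get generating sections $t_j$ of the $L_n^{-1}$.

By Lemma \ref{formal}, $(s_it_j)$ is a rank one matrix over $A_K$. Its class has the same restrictions as $L$, so it equals $L$. Therefore $G(K)=\cl^{\tau}(A_K)$.

\medskip
{\it Step 5} (Components). Let $L$ be a line bundle on $V_R$. We may assume that $R$ is countably generated. If $E$ is a matrix of $L$, then $I(E)+J_1A_R$ contains a power of $\m$. So $\nu$ is bounded on the fibers of $L$. By (\ref{bound}.3), they lie in finitely many cosets of $\cl^{\tau}(A_\Omega)$.

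Apply Step 3 to $L\boxtimes L^{-1}$ over $R\otimes_kR$. It shows that each coset cuts out a closed set of $\Omega$-points of $\spec R$. If $R$ is a domain, the space of these points is irreducible, so only one coset occurs.

Now use the families of Proposition \ref{count}. Their bases have $k$-points, so every coset contains a class defined over $k$. Moreover, $G(\Omega)$ is covered by the images of countably many irreducible schemes. So the profinite group $\pi_0(G)=\varprojlim\pi_0(G_n)$ is countable, hence finite. We define
$$
\cls_A:=\bigl(G\times\cl(A)\bigr)/G(k).
$$
This is a disjoint union of copies of $G$, indexed by the lattice $\cl(A)/\cl^{\tau}(A)$. It satisfies (\ref{main}.1) and (\ref{main}.3). Property (\ref{main}.2) follows from Step 3 and Chevalley's theorem for $G_1^{\circ}$.

\medskip
{\it Step 6} (The functor). By Steps 3 and 5, a line bundle on $V_R$ splits $\spec R$ into finitely many closed pieces, each of which maps to a copy of $G$. We obtain natural homomorphisms $\pic(V_R)\to\cls_A(R)$. Perfect schemes are $v$-sheaves \cite[\S4]{BS}, so it remains to show that these maps are locally bijective.

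Suppose that $L$ maps to zero. By Proposition \ref{closed}, for each $n$ it becomes trivial on $S_n^{\circ}$ over some affine $v$-cover of $\spec R$. The fiber product of all of these is again a $v$-cover. There $L$ is trivial by Lemma \ref{formal}.

For surjectivity, let $K$ be an algebraic closure of the function field of $G^{\circ}$, and $L\in\pic(V_K)$ the generic class. The difference map $\spec(K\otimes_kK)\to G^{\circ}$ is flat. It is onto, since every point is a difference of two generic points. It is the classifying map of $L\boxtimes L^{-1}$. Its translates by $k$-points cover $\cls_A$. \qed
\end{say}

\begin{say}[Proof of Theorem \ref{num}]
By Step 5, $\cls^{\tau}_A=G$. So (1) and (2) are equivalent, and they imply (3). If (3) holds, then $n\|L\|\leq C\nu(L^n)=o(n)$ by (\ref{bound}.3). Thus $\|L\|=0$, which gives (1). \qed
\end{say}

\section{Other open sets}\label{other.sec}

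We keep the notation of Section \ref{constr.sec} in the next two statements.

\begin{say}[Closed subgroups]\label{subgp}
Suppose that a subgroup of $G(\Omega)$ is the image of a countably generated affine $k$-scheme under a morphism to $G$. Then it is closed. Indeed, its images in the $G_n$ are pro-constructible subgroups, hence constructible and closed. It equals their limit by (\ref{sat}.1).
\end{say}

\begin{lem}\label{cartier}
Let $L$ be a line bundle on $V_R$ and $\eta\in\spec A$. The $k$-points $r$ of $\spec R$ for which the class $L_r$ is Cartier at $\eta$ form a closed set.
\end{lem}

Proof. We may assume that $\eta$ has height $\geq2$. By Lemma \ref{formal}, $L_r$ is Cartier at $\eta$ iff it is trivial on all thickenings of a surface section of $\hat A_\eta$. So let $B$ be the ring of functions on one of these punctured surfaces. We show that triviality on it is a closed condition on $r$.

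Choose $\Lambda=W[[t_1,\dots,t_e]]\to A$ such that $A/\eta$ is finite over $\Lambda$ and the preimage ${\mathfrak p}$ of $\eta$ is $(p)$ or $(0)$. Let $\kappa$ be an algebraic closure of the fraction field of $\Lambda/{\mathfrak p}$. Set $R':=(\Lambda/{\mathfrak p})_R\otimes_\Lambda\kappa$, and replace it by its perfection if ${\mathfrak p}=(p)$. There are compatible maps $\Lambda\to W(\kappa)$ and $\Lambda_R\to W(R')$. If ${\mathfrak p}=(p)$, they send the $t_i$ to Teichm\"uller elements. If ${\mathfrak p}=(0)$, recall that $W(R')=R'$.

The completion $B'$ of $B\otimes_{\Lambda_{\mathfrak p}}W(\kappa)$ is faithfully flat over $B$. It is a finite product of complete local rings of depth $2$ with residue field $\kappa$. Since $(A/\eta^m)_R=(A/\eta^m)\otimes_\Lambda\Lambda_R$ for every $m$, we get a map $A_R\to B'_{R'}$. Thus $L$ pulls back to a family over $R'$ on the punctured spectrum of $B'$.

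Each $k$-point $r$ of $R$ gives a $\kappa$-point $r'$ of $R'$, and the fiber at $r'$ is the pull-back of $L_r$. By Proposition \ref{closed}, it is trivial iff certain elements of $R'$ vanish at $r'$. Raise them to a $p$-power if ${\mathfrak p}=(p)$, expand them in a basis of $\kappa$, and clear denominators. The condition becomes the vanishing at $r$ of some elements of $(\Lambda/{\mathfrak p})_R$. This is closed. \qed

\begin{say}[Proof of Theorem \ref{main}]
Let $V\subset Y$ be as in Condition \ref{cond}. Choose an ample $H_Y$ on $Y$ and set $H:=H_Y\boxtimes\o(1)$ on $Y\times\p^1$. The completed cone
$$
A':=\textstyle\prod_{n\geq0}H^0(Y\times\p^1,H^n)
$$
is a complete, normal, local domain with residue field $k$. Because of the factor $\p^1$, its vertex locus has codimension $\geq2$. So the preimage $V'$ of $V\times\p^1$ is a big open subset of $\spec A'$. We apply Section \ref{constr.sec} to $A'$ and a big regular open subset of $V'$. Pull-back gives $\iota:\pic(V_R)\to\cls_{A'}(R)$.

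\medskip
{\it The kernel of $\iota$.} If $\iota(L)=0$, then after a $v$-cover the pull-back of $L$ to $V'_R$ is trivial. Choose a matrix $E$ for it from sections of $L^{\pm1}\otimes H^m$. The sections of $L_E$ are the vectors $x$ over $A'_R$ such that $E_{il}x_j=E_{ij}x_l$ for all $i,j,l$. These equations are homogeneous, so
$$
H^0(V'_R,L)=\textstyle\prod_{n\geq0}H^0(V_R\times\p^1,L\otimes H^n).
$$
Negative degrees do not occur, again because of the factor $\p^1$. The degree $0$ parts of a trivializing section and of its inverse now trivialize $L$ on $V_R$.

\medskip
{\it The image over a field.} Let $K$ be algebraically closed. Call a class on $A'_K$ {\it graded} if it comes from $\cl(Y_K\times\p^1)/{\mathbb Z}H=\cl(Y_K)$. The image of $\pic(V_K)$ consists of the graded classes that are Cartier on $V'_K$.

Both properties can be checked after a field extension. For the second this is faithful flatness. For the first we use Danilov's retraction $\cl(A'_K)\to\cl(Y_K)$ \cite{Dan}: extend a class across the zero section of the total space of $H^{-1}$, then restrict it to the regular locus of that section. This commutes with field extensions and is the identity on graded classes.

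\medskip
{\it The image is closed.} We show that both properties define closed subgroups of $G=\cls^{\tau}_{A'}$.

A class is graded iff it has a matrix whose entries are homogeneous, of degrees of the form $a_i+b_j$. For a graded class in $G$, choose the sections in (\ref{matrix}) to be homogeneous, with $s_it_i\notin\m^{N+1}$. The diagonal entries then have bounded degree. So do the others, as $E_{ij}E_{ji}=E_{ii}E_{jj}$. Hence the graded classes in $G$ form the image of a closed subscheme of ${\mathcal E}$, and (\ref{subgp}) applies.

Next take the family covering $G$ from Step 6 of (\ref{constr}). Apply Lemma \ref{cartier} to it over $\Omega$, at all points of $V'_\Omega$. The resulting closed set is invariant under $\operatorname{Aut}(\Omega/k)$, so it is defined over $k$. Its image is closed by (\ref{subgp}).

\medskip
{\it Conclusion.} Let $G'\subset G$ be the intersection of these two subgroups. Apply Proposition \ref{count} to $V$ and argue as in Step 5. It shows that $\pi_0(G')$ is finite, and that every coset of $G'(\Omega)$ in $\pic(V_\Omega)$ contains a class defined over $k$. Let $\pics_V\subset\cls_{A'}$ be the union of the corresponding translates of $G'$. This is a closed subgroup satisfying (\ref{main}.1--3), and $\iota$ factors through it. The generic point argument of Step 6 shows that $\iota$ is locally surjective onto it.

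Finally, two big open subsets of $Y$ give closed subgroups of the same $\cls_{A'}$. This proves (\ref{main}.4). \qed
\end{say}

\begin{say}[The local Picard scheme]\label{picloc.pf}
Let $V$ be the punctured spectrum of a normal $A$. By (\ref{lfp}.1), the generic class of $\pics^{\circ}_V$ is defined over the perfection of a finitely generated field. So the function field of $\pics_V^{\circ}$ is also the perfection of a finitely generated field. Hence its tower of algebraic quotients stabilizes, and $\pics_V^{\circ}$ is an algebraic group.
\end{say}

\section{Applications}

\begin{say}[Proof of Corollary \ref{finite.cor}]
We may assume that $\dim A_0\geq2$. Let $k_0$ be the residue field and $A:=(A_0)_{\bar k_0}$. Then $\cl(A_0)\subset\cl(A)$ by faithful flatness. Set $\Gamma:=\cl(A_0)\cap\cl^{\tau}(A)$. The quotient $\cl(A_0)/\Gamma$ is free of finite rank.

In (\ref{param}) we can choose the $y_i$ in $A_0$. Then ${\mathcal E}$ is defined over $k_0$, and $\Gamma$ is the image of the compact set ${\mathcal E}(k_0)$. By (\ref{elkik}.2) each map ${\mathcal E}(k_0)\to G_n(\bar k_0)$ is locally constant. So $\Gamma$ is the limit of its finite images in the $G_n$. The kernel of $\Gamma\to G_1$ is pro-$p$ by (\ref{ptors}). \qed
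\end{say}

\begin{say}[Proof of Corollary \ref{LN.cor}]
The map $\cl(Y)\to\pic(Y_F)$ is onto, and $\pic^{\circ}(Y_F)={\mathcal B}(F)$. The group $\cls^{\circ}_Y(k)$ is $\ell$-divisible for a prime $\ell\neq p$. The N\'eron--Severi group of $Y_F$ is free, so the image of $\cls^{\circ}_Y(k)$ lies in ${\mathcal B}(F)$. Now use (\ref{main}.3). \qed
\end{say}

\begin{say}[Proof of Theorem \ref{lef}]
The complement $Z$ of $V$ meets $(f=0)$ at most in $\m$, so $\dim Z\leq1$. Let $\Gamma\subset\pics_V$ be the subgroup in question. It is closed, by Proposition \ref{closed} applied to $B:=H^0(D^{\circ},\o)$ and to the faithfully flat families that cover $\pics_V$. We may assume that $k=\Omega$.

First we show that $\Gamma\subset\cls^{\tau}_A$. The length comparison below is borrowed from the proof of the depth $\geq3$ case in \cite{Stacks}. Let $L\in\Gamma$ and set $H_n:=H^1(V,L^n)$. There are exact sequences
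$$
H^0(V,L^n)\to B\to H_n\stackrel{f}{\to}H_n\to H^2_\m(A/f).
$$
Since $Z$ has codimension $\geq3$, $H_n$ is a finite module \cite[VIII.2.3]{SGA2}. It is supported on $Z$, hence $\len H_n[f]\leq\len(H_n/fH_n)$.

Multiplication by $st$ on $H_n$ factors through $H_0$, where $s$ and $t$ are sections of $L^n$ and $L^{-n}$. So $H_n$ is killed by $\ft(L)^{|n|}\operatorname{Ann}(H_0)$, and therefore $H_n/fH_n$ is killed by $\m^{C|n|}$ for $n\neq0$. The Matlis dual of $H^2_\m(A/f)$ is a finite module of dimension $\leq2$. We conclude that the image of $H^0(V,L^n)$ has colength $O(n^2)$ in $B$.

Let $w$ be a divisorial valuation on an irreducible component of $\spec B$, centered at the closed point. That component has dimension $\geq3$. By the Izumi--Rees theorem, the ideal $\{w\geq r\}$ has colength at least $cr^3$ for some $c>0$ and all large $r$. So there are sections $s$ of $L^n$ and $t$ of $L^{-n}$ with $w(s),w(t)=O(n^{2/3})$. Hence
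$$
\nu(L^n)\leq w(st)=O(n^{2/3}),
$$
and $L\in\cls_A^{\tau}$ by Theorem \ref{num}.

Next let $L\in\Gamma$ have finite order prime to $p$. Take a surface section with $y_1=f$. By (\ref{ptors}), $L$ is trivial on all its thickenings. So $L$ is trivial by Lemma \ref{formal}.

Thus $\Gamma$ is a closed subgroup of $G=\cls^{\tau}_A$ without prime-to-$p$ torsion. The kernel of $\Gamma\to G_1$ is pro-unipotent, hence uniquely divisible by all primes other than $p$. So the image of $\Gamma$ in $G_1$ has no prime-to-$p$ torsion either, and it is unipotent. This shows that $\Gamma$ is pro-unipotent. The last assertion follows from (\ref{picloc.pf}). \qed
\end{say}

\section{Open problems}

\subsection*{Non-normal schemes}
Normality enters mainly through Theorem \ref{bound}. The results of \cite{Kol} suggest that it can be traded for codimension.

\begin{ques}
Does Theorem \ref{main} hold if $Y$ is only $S_2$ and $Y\setminus V$ has codimension $\geq3$?
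\end{ques}

\subsection*{Universal families}
Our construction gives a tautological family on a faithfully flat cover of $\cls_A$.

\begin{ques}
Does such a family exist on an \'etale cover?
\end{ques}

\end{document}
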